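# The Cohen–Lenstra threshold for determinantal hypertrees in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, for every dimension $d\ge2$ and every prime $p$, whether the $p$-torsion of a determinantal $d$-hypertree is asymptotically Cohen–Lenstra distributed. This happens exactly when $d$ is below a critical dimension $d_p=(\log p)^{1+o(1)}$. Above $d_p$ the $p$-rank grows like a power of the number of vertices. We also find the limit law for $d=p=2$, the remaining case of a problem of Kahle and Newman.

## 1. Introduction

Fix $d\ge2$. A *hypertree* is a $d$-complex on $[n]$ with complete $(d-1)$-skeleton, $N=\binom{n-1}{d}$ top faces, and finite $H_{d-1}(\cdot;\mathbb Z)$. The *determinantal hypertree* $T$ is chosen with probability proportional to the squared order of this group [K, L]. Put $\Gamma=H_{d-1}(T;\mathbb Z)$. Let $\Gamma_p$ be its Sylow $p$-subgroup and $r_p=\dim\Gamma/p\Gamma$. The Cohen–Lenstra law on finite abelian $p$-groups is
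$$\mathrm{CL}_p(G)=|\mathrm{Aut}\,G|^{-1}\prod_{i\ge1}(1-p^{-i}).$$

**Previous results.** For $d=2$, Kahle and Newman [KN] conjectured that $\Gamma_p$ converges to $\mathrm{CL}_p$. Mészáros [M1] proposed counting typical and atypical cocycles separately. He disproved the conjecture for $p=2$ [M2], proved that $r_p=o(n^2)$ in probability [M3, M4], and classified the supports of bounded cocycles that occur [M5]. Recently Jung [J] proved the conjecture for all odd $p$.

All these results concern $d=2$. For $d\ge3$ the growth rate of $|\Gamma|$ is known [M6], but to my knowledge no limit law for $\Gamma_p$ was known for any prime. Nor was one known for $d=p=2$.

**New results.** Call subsets of $[n]$ of sizes $d-1,d,d+1$ *ridges*, *cells* and *simplices*. Two cells are *adjacent* if they share a ridge. A *cochain* is an alternating function $f$ on $[n]^d$ that vanishes on tuples with a repeated entry. Its support $S(f)$ is a set of $|f|$ cells, with vertex set $V(f)$. We call $f$ *connected* if $S(f)$ is nonempty and connected under adjacency.

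A simplex $\sigma$ is *allowed* by $f$ if $\delta f(\sigma)=0$. We call $f$ *rigid* if no nonzero real cochain supported in $S(f)$ has zero coboundary on all allowed simplices. An allowed simplex containing one cell of $S(f)$ contains a second, so rigidity does not depend on $n$. Define
$$\gamma(d,p)=\max\{|V(f)|-|f| : f\text{ connected and rigid, with values in }\mathbb F_p\}.$$
We write "whp" for "with probability tending to 1 as $n\to\infty$".

**Theorem 1.** Let $\gamma=\gamma(d,p)$.

(a) If $\gamma<0$, then $\Gamma_p$ converges in distribution to $\mathrm{CL}_p$. For finitely many such primes the convergence is joint, with independent limits.

(b) If $\gamma=0$, then all exponential moments of $r_p$ are bounded, but $\Gamma_p$ does not converge to $\mathrm{CL}_p$.

(c) If $\gamma>0$, there are $c,C>0$ such that $cn^\gamma\le r_p\le Cn^\gamma$ whp.

**Theorem 2.** We have $\gamma(d+1,p)\ge\gamma(d,p)+1$. Hence the Cohen–Lenstra law holds exactly for $d<d_p:=\min\{d\ge2:\gamma(d,p)\ge0\}$. Moreover:

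- $\gamma(d,2)=d-2$.
- $d_p\ge4$ for every odd $p$, and $d_3=4$.
- $d<d_p$ whenever $p>(d+1)^{3(d-1)}$, and $d_p=O(\log p)$.

So in each dimension the law holds for all but finitely many primes. In dimension three it holds exactly for the odd primes.

**Theorem 3.** Let $d=2$. Let $\theta\in(0,1)$ solve $\theta=e^{2\theta-2}$, put $x=\theta/(1-\theta)$, and set
$$\lambda=\tfrac23(\theta x)^3+\sum_{k\ge5,\ k\text{ odd}}\frac{2x^k}{k}\approx5.45\cdot10^{-4}.$$
For every finite abelian 2-group $G$,
$$\mathbb P(\Gamma_2\cong G)\longrightarrow \mathrm{CL}_2(G)\sum_{j\ge0}e^{-\lambda}\frac{\lambda^j}{j!}\,|\mathrm{Sur}(G,\mathbb F_2^j)|.$$

Mészáros [M1] proved that a union of sufficiently many independent copies of $T$ is a coboundary expander whp, and conjectured that two copies suffice. Expansion forces the mod 2 homology to vanish, so the next theorem disproves this for $d\ge7$.

**Theorem 4.** The union of $k$ independent copies of $T$ has $H_{d-1}(\cdot;\mathbb F_2)=0$ whp if and only if $5k>d+3$.

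**Method.** We use the moment method. Several ingredients extend arguments that Jung [J] gives for $d=2$: Lemmas 5(a) and 16, the truncated determinant in Proposition 13, the moment bound (8), and the split graph in Section 7. He also uses rooted forests for sparse cocycles.

The main new difficulty is that for $d\ge3$ a sparse cochain can be dense in links of many different dimensions. We treat all these scales at once (Proposition 11), using a cofilling inequality and a sampling argument. Sampling also replaces the graphon analysis of [M4, J].

## 2. Preliminaries

Coefficient groups $A,G$ are finite abelian. Constants $c,C>0$ may depend on all fixed parameters, and $n$ is large. We write $M[W]$ for a principal submatrix.

We also use cochains $g$ on $k$-sets for other $k$. Let $\|g\|$ be the least support size in the class of $g$ modulo coboundaries; for $k=1$ the coboundaries are the constants. Call $g$ *minimal* if $|g|=\|g\|$. With $g_v=g(v,\cdot)$ and $\delta g_v=\delta(g_v)$, we have
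$$(\delta g)_v=g-\delta g_v.\tag{1}$$

There are $|A|^N$ classes of $A$-valued cochains on cells. Those of cocycles of $T$ form $H^{d-1}(T;A)=\mathrm{Hom}(\Gamma,A)$. The *weight* of $f$ is
$$\pi(f)=\mathbb P(f\text{ is a cocycle of }T).$$

We use Wood's moment theorem [W, §2.1]. Let $Y,Y_n$ be random finite abelian groups whose orders involve only a fixed finite set of primes. Suppose that, for every such group $G$,
$$\mathbb E|\mathrm{Sur}(Y_n,G)|\to\mathbb E|\mathrm{Sur}(Y,G)|=O(|\wedge^2G|).$$
Then $Y_n\to Y$ in distribution. For a product of independent Cohen–Lenstra groups at distinct primes, all these moments equal 1.

### Determinants

Let $\partial$ be the cell–simplex boundary matrix. Then $P=\partial^{\mathsf T}\partial/n$ is an orthogonal projection of rank $N$ with diagonal entries $(d+1)/n$, and $\mathbb P(U\subset T)=\det P[U]$ [K, L]. The matrix $E=I-\partial\partial^{\mathsf T}/n$ projects onto the real coboundaries. Its entries are $d/n$ on the diagonal, $\pm1/n$ for adjacent cells, and zero otherwise.

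Put $L_f=\sum_{\sigma\text{ allowed}}(\partial\sigma)(\partial\sigma)^{\mathsf T}$. Then $f$ is rigid exactly when $\det L_f[S(f)]>0$. Orient the cells, and define
$$q_\tau(a)=q^f_\tau(a)=\tfrac1n\,|\{v\in[n]:\delta f_v(\tau)=a\}|.$$
Let $B=\operatorname{supp}\delta f$. By (1) and Hadamard's inequality,
$$\pi(f)=\det(I-P[B])=\det(L_f/n+E)\le\prod_\tau q_\tau(f(\tau)).\tag{2}$$
The connected components $f^{(i)}$ of $f$ have disjointly supported coboundaries. So Fischer's inequality gives
$$\pi(f)\le\prod_i\pi(f^{(i)}).\tag{3}$$
Components of a cocycle are cocycles, and components of a minimal cochain are minimal.

**Lemma 5.** (a) If each ridge lies in at most $n/(2d)$ cells of a set $W$, then
$$\pi(f)\le e^{4d|W|/n}\,n^{-|W|}\det L_f[W]\prod_{\tau\notin W}q_\tau(f(\tau)).$$

(b) For fixed $f$ with $|f|=m$, we have $\pi(f)=(1+o(1))e^{-dm}n^{-m}\det L_f[S(f)]$.

*Proof.* Let $Q$ be the coordinate projection killing $W$. Write $E=M_0M_0^{\mathsf T}$, where $M_0$ has orthonormal columns. Write $L_f/n=M_1M_1^{\mathsf T}$, where $M_1$ has $N$ columns in $\ker E$. The square matrix $(M_1,QM_0)$ is block triangular with respect to $\ker E\oplus\operatorname{im}E$. Hence
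$$\det(L_f/n+QEQ)=\pi(f)\det(M_0^{\mathsf T}QM_0)^2=\pi(f)\det(I-E[W])^2.\tag{4}$$
Row sums give $\|E[W]\|_{\rm op}\le1/2$, so $\det(I-E[W])\ge e^{-2d|W|/n}$. Fischer's inequality now gives (a).

For (b), take $W=S(f)$. By (a) we may assume that $f$ is rigid. In the matrix on the left of (4), the $W$-block is $L_f[W]/n$, and the off-diagonal block has norm $O(1/n)$. The remaining block is $I-M$, where $M\succeq0$ has norm $O(1/n)$ and trace $dm+O(1/n)$. Taking a Schur complement proves (b). ∎

### Excess and knots

The *excess* of a connected set $S$ of cells is $t(S)=d-1+|S|-|V(S)|$. List $S$ so that each cell after the first is adjacent to an earlier one. Call a cell *stale* if it lies in the union of the earlier cells. Exactly $t(S)$ cells are stale. In particular, passing to a connected subset does not increase the excess.

A *knot* is a connected set of positive excess. Three cells of one simplex form a knot. The non-stale cells contain no knot, since any $j\ge1$ of them span at least $d+j-1$ vertices.

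Put $\gamma_A=\max_{p\mid|A|}\gamma(d,p)$. Every connected rigid $A$-valued $f$ satisfies
$$|V(f)|-|f|=d-1-t(S(f))\le\gamma_A.\tag{5}$$
To see this, map the group generated by the values of $f$ onto some $\mathbb F_p$ and take a component. This shrinks the support and enlarges the allowed set, so it preserves rigidity.

**Lemma 6.** Let $W\subset S(f)$ have no three cells in one simplex. Regard an allowed simplex containing two cells of $W$ as an *edge* on $W$, and one containing a single cell as a *half-edge*. Then
$$\det L_f[W]=\sum_U4^{z(U)},$$
summed over certain sets $U$ of edges and half-edges, called *bases*. Each component of a base is either a tree with exactly one half-edge, or unicyclic with no half-edge. Here $z(U)$ is the number of cycles, and the cells of each cycle form a knot.

Given $U$, the cochain $f$ is determined by its values off $W$ and on one cell of each cycle.

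*Proof.* By Cauchy–Binet, the determinant is the sum of the squared $W\times U$ minors of $\partial$. In a nonzero minor each component is square. So it has one of the two stated shapes, with determinant $\pm1$ or $\pm2$ respectively.

Suppose all consecutive cells of a cycle meet in the same ridge $\rho$. Then the real cochain $u(\rho,x)=1$ annihilates the columns of the cycle, and the minor vanishes. Otherwise some cell of the cycle lies in the union of its two neighbours, so the cycle is a knot. For the last claim, solve the equations $\delta f(\sigma)=0$, $\sigma\in U$, one at a time. ∎

A family of $(j+1)$-sets is *closed* if each $j$-subset of a member lies in another member.

**Lemma 7.** For $j\ge2$, a nonempty closed family $U$ has at most $|U|$ vertices. If equality holds, $U$ contains all facets of some $(j+2)$-set.

*Proof.* A member through $v$ has $j$ facets through $v$, and these give $j$ further members. So all vertex degrees are at least $j+1$, which proves the bound.

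In the case of equality, the $j+1$ members through $v$ pairwise share facets, and no three share the same facet. They therefore lie in one $(j+2)$-set $Z$. The same argument at another vertex of $Z$ supplies the last facet of $Z$. ∎

## 3. A cofilling inequality

Part (a) below is due to Meshulam and Wallach [MeW]. Bounds of type (b) for $k=2,3$ over $\mathbb F_2$ are due to Matoušek and Wagner [MaW]. Our fat and thin sets are in the spirit of [EK].

**Lemma 8.** Let $g$ be a cochain on $k$-sets, where $k\ge1$.

(a) $\|g\|\le(k+1)|\delta g|/n$.

(b) There is $\epsilon_1=\epsilon_1(k)>0$ such that $\|g\|\le(k+\frac12)|\delta g|/n$ whenever $|\delta g|\le\epsilon_1n^{k+1}$.

*Proof.* Let $B=\operatorname{supp}\delta g$, and let $\deg\tau$ count the members of $B$ containing the $k$-set $\tau$. Choose $v$ uniformly and put $h=(\delta g)_v$. By (1), $h$ is in the class of $g$. Also $\mathbb P(h(\tau)\ne0)=\deg\tau/n$. This proves (a).

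Fix a small $\eta>0$. For some $\alpha\in\{\eta,\eta^2,\dots,\eta^{\lceil1/\eta\rceil}\}$, the sets with degree in $[\eta\alpha n,\alpha n)$ have total degree at most $\eta(k+1)|B|$. Call these sets *medium*, those of larger degree *fat*, and the rest *thin*. Split $h$ accordingly.

There are $F\le(k+1)|B|/(\alpha n)$ fat sets. By the Kruskal–Katona theorem, at most $C_kF^{1+1/k}$ members of $B$ have only fat facets. This is at most $\eta|B|$ if $\epsilon_1$ is small. Therefore
$$\mathbb E|h_{\rm fat}|\le(k+\eta)|B|/n,\qquad\mathbb E|h_{\rm med}|\le\eta(k+1)|B|/n.$$

Suppose $\delta h_{\rm thin}(\sigma)\ne0$. Then $h$ is nonzero on a thin facet of $\sigma$, and one of the following holds.

- $\sigma\in B$. The expected number of such $\sigma$ is at most $(k+1)\eta\alpha|B|$.
- $h$ is nonzero on a medium facet of $\sigma$. The expected number is at most $n\,\mathbb E|h_{\rm med}|$.
- $\sigma$ has a fat facet. The expected number is at most $Fn\cdot k\eta\alpha$.

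Each bound is $O_k(\eta)|B|$. By (a), $\mathbb E\|h_{\rm thin}\|=O_k(\eta)|B|/n$. Thus $\|g\|\le(k+O_k(\eta))|B|/n$. ∎

Write $y_\tau=1-q_\tau(0)$.

**Corollary 9.** There are $\epsilon_0,c_0>0$, depending only on $d$, such that every minimal $f$ with $|f|\le\epsilon_0n^d$ satisfies
$$\sum_\tau y_\tau\ge(1+c_0)|f|.$$

*Proof.* Put $m=|f|$. We have $\sum_\tau y_\tau=\frac1n\sum_v|\delta f_v|$ and $\sum_v|f_v|=dm$. Each $f_v$ is minimal: a coboundary reducing $f_v$, restricted to $[n]\setminus v$ and coned at $v$, would reduce $f$.

By Lemma 8, $|\delta f_v|/n\ge|f_v|/d$ always. If $|f_v|\le\epsilon_1n^{d-1}$, then $|\delta f_v|/n\ge|f_v|/(d-\frac12)$. At most $dm/(\epsilon_1n^{d-1})$ vertices fail this condition. They span at most $(d/\epsilon_1)^d\epsilon_0^{d-1}m\le m/2$ cells if $\epsilon_0$ is small. So the other vertices contribute at least $m/2$ to $\sum_v|f_v|$, and the claim follows. ∎

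We fix such an $\epsilon_0\le1/(4(d+1)!)$.

## 4. Sparse cocycles

**Proposition 10.** A connected rigid cochain has excess at least 1. For $m\le n^{1/10}$, the connected $A$-valued cochains with $m$ cells and excess $t$ have total weight at most
$$Cn^{d-1}(Cm^5/n)^t(de^{1-d})^m.$$

Note that $de^{1-d}<1$.

*Proof.* Let $X$ be the set of stale cells in some listing of $S=S(f)$, and let $W=S\setminus X$. Since $W$ contains no knot, Lemma 6 applies and no base has a cycle. Each half-edge contains a cell of $X$. If $t=0$ there are thus no bases, and $f$ is not rigid.

Each cell of $S$ lies in at least $n-d-m$ simplices containing no other cell of $S$. So $\prod_{\tau\notin S}q_\tau(0)\le Ce^{-dm}$. The diagonal entries of $L_f[S]$ are at most $m$. Lemma 5(a) and Fischer's inequality give
$$\pi(f)\le Ce^{-dm}n^{-m}m^t\,|\{\text{bases }U\}|.$$

Turn each half-edge of $U$ into an edge to a cell of $X$, and extend the resulting forest to a spanning tree of $S$. The pair $(f,U)$ is determined by this tree, the set $X$, the $t-1$ added edges, and $f|_X$. So each tree accounts for at most $(m^2|A|)^t$ pairs.

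It remains to count trees of $m$ cells with excess $t$. By Cayley's formula the shape contributes a factor $m^{m-2}/m!\le e^m$. The root has at most $n^d$ positions. Each further cell drops one of the $d$ vertices of its parent and adds one. Exactly $t$ of the added vertices are old. So there are at most
$$e^mn^dd^m\,(m(m+d))^t\,n^{m-1-t}$$
trees. Multiplying the bounds completes the proof. ∎

### Fingerprints

Put $\ell=\log n$. For a cell $\tau$ let
$$I_\tau=\{v:\rho\cup v\in S(f)\text{ for some ridge }\rho\subset\tau\},\qquad s_\tau=|I_\tau|.$$
Then $\sum_\tau s_\tau\le dn|f|$. Also $\delta f_v(\tau)\ne0$ implies $v\in I_\tau$.

Let $R\subset[n]$ contain each vertex independently with probability $\ell^{-2}$. The *fingerprint* of $f$ is its restriction to the cells meeting $R$. It determines $I_\tau\cap R$, and also $\delta f_v$ for $v\in R$.

Call $R$ *good* for $f$ if the fingerprint has support size at most $4d|f|\ell^{-2}$ and, for every cell $\tau$,
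$$\big|\ell^2|Z\cap R|-|Z|\big|\le\ell^{-1}\max(s_\tau,\ell^6)\tag{6}$$
holds for $Z=I_\tau$ and for each set $Z=\{v:\delta f_v(\tau)=a\}$ with $a\ne0$.

By Bernstein's inequality, each instance of (6) fails with probability at most $2e^{-c\ell^2}$. With Markov's inequality, this shows that $R$ is good for $f$ with probability at least $1/2$. So for any set of cochains, some $R$ is good for a subset carrying half the weight.

A *family* is a set of cochains for which the same $R$ is good and the fingerprint is the same. For a given $R$, the cochains with $|f|\le m$ fall into $e^{O(m/\ell)}$ families.

**Proposition 11.** For $n^{1/10}\le m\le\epsilon_0n^d$, the connected minimal $A$-valued cochains with $m$ cells have total weight at most $e^{-cm}$.

*Proof.* It suffices to bound the weight of one family $\mathcal F$ of such cochains. All error terms below are uniform.

**Step 1: heavy and light cells.** Call a cell *heavy* if $\ell^2|I_\tau\cap R|\ge2\ell^6$, and *light* otherwise. This depends only on $\mathcal F$. By (6), a light cell has $s_\tau\le D:=3\ell^6$. For heavy $\tau$ and $f,f'\in\mathcal F$, it gives $|q^f_\tau(a)-q^{f'}_\tau(a)|\le Cs_\tau/(n\ell)$ for all $a$. Put $\bar q_\tau(a)=\max_{f\in\mathcal F}q^f_\tau(a)$. Then
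$$\sum_{\tau\text{ heavy}}\sum_a\big(\bar q_\tau(a)-q^f_\tau(a)\big)=o(m)\qquad(f\in\mathcal F).\tag{7}$$

Write $f=g+h$, where $g$ is supported on heavy cells and $h$ on light cells, and put $S_0=S(h)$. Let $Y_1$ and $Y_0$ be the sums of $y_\tau$ over all heavy and all light cells respectively. Put $\omega=1/(1+c_0)$ and $\kappa=(1+c_0)e^{-c_0}<1$. Corollary 9 says that
$$1\le\kappa^m\omega^me^{(1-\omega)(Y_0+Y_1)}.$$
Apply Lemma 5(a) with $W=S_0$. The light cells outside $S_0$ contribute at most $e^{-Y_0+mD/n}$. Hence $\pi(f)\le\kappa^me^{o(m)}\Psi_1\Psi_0$, where
$$\Psi_1=\omega^{|g|}e^{(1-\omega)Y_1}\prod_{\tau\text{ heavy}}\bar q_\tau(g(\tau)),\qquad
\Psi_0=(\omega/n)^{|h|}\,e^{-\omega Y_0}\det L_f[S_0].$$

By (7), $Y_1$ is constant on $\mathcal F$ up to $o(m)$, and
$$\prod_{\tau\text{ heavy}}\Big(\bar q_\tau(0)+\omega\sum_{a\ne0}\bar q_\tau(a)\Big)\le e^{-(1-\omega)Y_1+o(m)}.$$
So $\Psi_1$ sums over $g$ to at most $e^{o(m)}$. It remains to prove that $\sum_h\Psi_0\le e^{o(m)}$ for each fixed $g$, where $h$ ranges over the light parts with $g+h\in\mathcal F$.

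**Step 2: many small knots.** Put $K=\ell^{1/4}$ and $k=\lceil m\ell^{-1/2}\rceil$. Consider those $h$ for which $S_0$ contains $k$ disjoint knots of size at most $K$.

Extend spanning trees of these knots to a spanning forest of $S(f)$ whose roots are the cells of $S(g)$. If $g=0$, use one tree with an arbitrary root. Encode the forest in depth-first order. Its plane shape, the knot edges, the dropped vertices and the values have $C^m$ possibilities.

Each added vertex has at most $n$ choices. But in each knot, some cell adds a vertex belonging to an earlier cell of that knot, which leaves at most $dK$ choices. Marking these cells costs a factor $2^m$. So there are at most $n^dC^mn^{|h|}(dK/n)^k$ such $h$.

Each has $\Psi_0\le(D/n)^{|h|}$ by Hadamard's inequality. Their total is at most $n^d(CD)^m(dK/n)^k\le1$.

For every other $h$, let $X$ be the union of a maximal collection of disjoint knots of size at most $K$ in $S_0$. Then $|X|\le m/K$, and $W=S_0\setminus X$ contains no such knot. Lemma 6 applies to $W$, and each base has at most $m/K$ cycles. Thus
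$$\det L_f[S_0]\le(4D)^{m/K}\,|\{\text{bases }U\}|=e^{o(m)}|\{\text{bases }U\}|.$$

**Step 3: the exponential factor.** A *source* is a pair $(\tau,v)$ with $\tau$ light, $v\notin\tau$ and $\delta g_v(\tau)\ne0$. Let $\Lambda$ be the number of sources. Let $b(\tau)\le dn$ be the number of light cells adjacent to $\tau$. Neither depends on $h$. We claim that
$$nY_0\ge\Lambda+\sum_{\tau\in S_0}b(\tau)-O(mD).$$

Compare the contributions of each simplex to $nY_0$ and to $\Lambda+\sum b(\tau)$. They agree if it contains no cell of $S_0$. They also agree if it contains one cell of $S_0$ and no other cell of $S(f)$. At most $mD$ simplices remain, and each contributes $O(1)$. This proves the claim.

Put $w(\tau)=(\omega/n)e^{-\omega b(\tau)/n}$. It now suffices to show that
$$\sum_{(h,U)}\ \prod_{\tau\in S_0}w(\tau)\le e^{\omega\Lambda/n+o(m)}.$$

**Step 4: summing over forests.** Given $(h,U)$, delete one edge from each cycle of $U$. Turn each half-edge containing a cell of $X$ into an edge to such a cell. Any other half-edge $\tau\cup v$, with $\tau\in W$, has $\delta g_v(\tau)=f(\tau)\ne0$, so it gives a source.

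We obtain a forest on $S_0$. Each component either carries exactly one source or is *free*, and at most $2m/K$ components are free. Since $S(f)$ is connected, we can attach each free component by one *special* edge, so as to obtain a forest rooted at sources and at the cells of $S(g)$. If $g=0$, we instead obtain one tree with an arbitrary root.

This marked forest determines $(h,U)$ once we specify $X$, the deleted edges, and the values on $X$ and on one cell of each cycle. These data have at most $(CDK)^{Cm/K}=e^{o(m)}$ possibilities.

Give each cell $\tau\in S_0$ the factor $w(\tau)e^{-d/\ell}$, and each special edge the factor $1/\ell$. This changes the product by a factor $e^{o(m)}$. Let $\vartheta(\tau)$ be the sum of these products over all marked trees of light cells rooted at $\tau$. Then $\vartheta(\tau)\le\omega/n$, by induction on the permitted height, because
$$w(\tau)e^{-d/\ell}\Big(1+(1+\ell^{-1})\frac\omega n\Big)^{b(\tau)}\le\frac\omega n.$$
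All edges at $S(g)$ are special. So for $g\ne0$ the sum over marked forests is at most
$$\Big(1+\frac\omega n\Big)^{\Lambda}\Big(1+\frac{\omega}{n\ell}\Big)^{dnm}\le e^{\omega\Lambda/n+o(m)}.$$
For $g=0$ it is at most $n^d=e^{o(m)}$. ∎

**Corollary 12.** The connected minimal $A$-valued cochains with $|f|\le\epsilon_0n^d$ have total weight $O(n^{\gamma_A})$. The expected number of classes in $H^{d-1}(T;A)$ with $\|f\|\le\epsilon_0n^d$ is at most $\exp(Cn^{\gamma_A})$.

*Proof.* By Lemma 5(a), a non-rigid $f$ with $|f|\le n^{1/10}$ has weight zero. By (5), we may therefore sum Proposition 10 over $t\ge d-1-\gamma_A$ only. Together with Proposition 11, this gives the first claim. The second follows from (3). ∎

## 5. Dense cocycles

Call a $G$-valued class $f$ *$\epsilon$-spread* if $\|\psi f\|>\epsilon n^d$ for every surjection $\psi$ from $G$ onto a group of prime order.

**Proposition 13.** For every $G$ and every $0<\epsilon\le\epsilon_0$, the expected number of $\epsilon$-spread classes in $H^{d-1}(T;G)$ tends to 1.

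For a character $\chi\ne1$ of $G$, and uniform $v\in[n]$ and $x\in[n]^d$, define
$$\mu_\chi(f)=\mathbb E_{v,x}\chi(\delta f(v,x)),\qquad\beta_\chi(f)=\mathbb E_x\big|\mathbb E_v\chi(\delta f(v,x))\big|^2.$$
Call $f$ *$\eta$-typical* if $|\mu_\chi|+\beta_\chi\le\eta$ for all $\chi\ne1$. Call it *$\eta$-irregular* if some $\chi\ne1$ has both $|\mu_\chi|+\beta_\chi>\eta$ and $\operatorname{Re}\mu_\chi<1-\eta$.

We use Finner's inequality [F]. If functions $\phi_i$ depend on independent variables, each of which occurs in at most $r$ of them, then $|\mathbb E\prod\phi_i|\le\prod\|\phi_i\|_{L^r}$.

**Lemma 14.** For fixed $\eta>0$, the $\eta$-irregular cochains have total weight at most $e^{-cn^d}$.

*Proof.* It suffices to treat one character $\chi$ and one family $\mathcal F$. By (6), the numbers $q^f_\tau(a)$ vary by $O(1/\ell)$ on $\mathcal F$. Normalising their maxima gives probability vectors $\tilde q_\tau$ with $q^f_\tau\le(1+o(1))\tilde q_\tau$. Let $F$ be the random cochain with independent values $F(\tau)\sim\tilde q_\tau$. By (2),
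$$\pi(f)\le e^{o(n^d)}\,\mathbb P(F=f)\qquad(f\in\mathcal F).$$

Put $\alpha(x)=\mathbb E\chi(F(x))$, $u=\mathbb E_x|\alpha(x)|^2$, and $\Phi(f)=\mathbb E_x\chi(f(x))\overline{\alpha(x)}$. For $f\in\mathcal F$ we have $\mathbb E_v\chi(\delta f_v(x))=\alpha(x)+o(1)$ uniformly. So (1) gives
$$\beta_\chi(f)=u+o(1),\qquad\mu_\chi(f)=\Phi(f)+o(1).$$
On the other hand $\mathbb E\Phi(F)=u$, while Finner's inequality gives
$$|\mathbb E\mu_\chi(F)|\le\|\alpha\|_{L^d}^{d+1}+o(1)\le u^{1+1/d}+o(1).$$

Changing one value of $F$ changes $\Phi$ and $\mu_\chi$ by $O(n^{-d})$. Fix $\zeta>0$. By McDiarmid's inequality, both are within $\zeta$ of their means, except with probability $e^{-cn^d}$. Any $f\in\mathcal F$ outside this exceptional event has
$$u\le u^{1+1/d}+3\zeta,\qquad|\mu_\chi(f)-u|\le2\zeta.$$
For small $\zeta$, the first inequality forces $u$ to be near 0 or near 1. So $\chi$ does not witness irregularity of $f$. ∎

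**Lemma 15.** For fixed $\eta\in(0,1)$ and large $n$, a uniformly random cochain fails to be $\eta$-typical with probability at most $\exp(-c\eta^{d/(d+1)}n^d)$. Here $c$ does not depend on $\eta$.

*Proof.* Fix $\chi\ne1$, put $z=\chi\circ f$, and define $\varrho$ by $3\varrho^{1+1/d}=\eta$. A *cylinder intersection* is an intersection of $d$ subsets of $[n]^d$, where membership in the $i$th does not depend on coordinate $i$.

We use weak regularity [FK]. For $\zeta>0$ there is a partition, generated by at most $\zeta^{-2}$ cylinder intersections, whose conditional expectation $z'$ of $z$ satisfies $|\mathbb E_x(z-z')1_Z|\le\zeta$ for every cylinder intersection $Z$. Indeed, refining by a violating $Z$ raises $\|z'\|_{L^2}^2$ by at least $\zeta^2$.

The quantity $\mu_\chi$ is the average of a product of $d+1$ factors $z$ or $\bar z$, with each variable in $d$ factors. Similarly,
$$\beta_\chi=\mathbb E_{v,v',x}\,\chi(\delta f_{v'}(x)-\delta f_v(x))$$
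has $2d$ factors, with each variable in at most $2d-2$ of them. In both products, different factors use different $d$-sets of variables. So replacing $z$ by $z'$ one factor at a time costs $O(\zeta)$. If $\|z'\|_{L^2}^2\le\varrho$, Finner's inequality then gives $|\mu_\chi|+\beta_\chi\le2\varrho^{1+1/d}+O(\zeta)$. This is at most $\eta$ for small $\zeta$.

There are $e^{O(n^{d-1})}$ possible partitions. For each, take a $\frac12$-net of bounded size in the $L^2$ unit sphere of its measurable functions. If $\|z'\|_{L^2}^2>\varrho$, some $\phi$ in the net has $|\mathbb E_xz\bar\phi|\ge\sqrt\varrho/2$. Tuples with repeated entries contribute $O(n^{-1/2})$ to this average. The cells contribute independent centred terms. Hoeffding's inequality bounds the probability by $4e^{-c\varrho n^d}$, and a union bound finishes the proof. ∎

The next count follows [J]; compare also [ALLM].

**Lemma 16.** For every $A$ there is $\epsilon_2>0$ such that the expected number of nonzero $A$-valued $d$-cycles of $T$ with at most $\epsilon_2n^d$ simplices is $o(1)$.

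*Proof.* Supports of cycles are closed. By Fischer's inequality it suffices to show that $\sum|A|^{|U|}\det P[U]=o(1)$, summed over closed families $U$ that are connected through shared cells and have size $k\le\epsilon_2n^d$. We have $\det P[U]\le((d+1)/n)^k$. Since $T$ contains no boundary of a $(d+2)$-set, Lemma 7 shows that each fixed $k$ contributes $O(1/n)$.

The adjacency graph of $U$ has minimum degree at least 3. So it has a spanning tree with at least $k/4$ leaves [KW]. For each leaf and each of its cells, point to another member containing that cell. This digraph has out-degree at most $d+1$, so it has an independent set of $j=\lceil k/(8d+12)\rceil$ leaves. Deleting them leaves a connected family covering the same cells.

That family has at most $n^{d+1}(Cn)^{k-j}$ possibilities. By Kruskal–Katona, its cells span at most $Ck^{1+1/d}$ simplices. So the deleted members have at most $(Ck^{1/d})^j$ possibilities. Size $k$ therefore contributes at most
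$$n^{d+1}\big(C(k/n^d)^c\big)^k.$$
For large $k_0$ and small $\epsilon_2$, the sum over $k_0\le k\le\epsilon_2n^d$ is $o(1)$. ∎

*Proof of Proposition 13.* Take $\eta$ small. If $\operatorname{Re}\mu_\chi\ge1-\eta$, then $|\delta\psi f|\le C\eta n^{d+1}$ for a prime-order quotient $\psi$ factoring through $\chi$. By Lemma 8(a), such an $f$ is not spread. So every spread class is typical or irregular.

Conversely, if $f$ is typical, then each $\psi\delta f$ is nonzero on more than a quarter of $[n]^{d+1}$. Hence $\|\psi f\|\ge|\delta\psi f|/n>\epsilon_0n^d$, and $f$ is spread. By Lemma 14, it remains to show that the typical classes have total weight $1+o(1)$.

Let $\Xi$ be the diagonal matrix with entries
$$\xi_\sigma=|G|\,1_{\delta f(\sigma)=0}-1=\sum_{\chi\ne1}\chi(\delta f(\sigma)).$$
Put $M=P\Xi P$ and write $\det(I+zM)=\sum_ke_kz^k$. Then
$$e_k=\sum_{|U|=k}\det P[U]\prod_{\sigma\in U}\xi_\sigma,\qquad\sum_ke_k=\mathbb E\prod_{\sigma\in T}(1+\xi_\sigma)=|G|^N\pi(f).$$
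So the required weight is $\mathbb E_f[1_{\rm typical}\sum_ke_k]$, with $f$ uniform.

We have $\operatorname{tr}M=\frac{d+1}n\sum_\sigma\xi_\sigma$. Also $\operatorname{tr}M^2$ is the sum of the squared entries of $\partial\Xi\partial^{\mathsf T}/n$, so
$$\operatorname{tr}M^2=\sum_\tau\Big(\frac1n\sum_{\sigma\supset\tau}\xi_\sigma\Big)^2+O(n^{d-1}).$$
For typical $f$ this gives $|\operatorname{tr}M|+\operatorname{tr}M^2\le C_1\eta n^d$, with $C_1$ independent of $\eta$. On the circle $|z|=2$,
$$|\det(I+zM)|\le\exp(2|\operatorname{tr}M|+2\operatorname{tr}M^2).$$
Cauchy's estimate gives $|e_k|\le2^{-k}e^{2C_1\eta n^d}$. With $k_1=\lceil4C_1\eta n^d\rceil$, we get $\sum_{k>k_1}|e_k|=o(1)$ for typical $f$.

For every $f$, the matrix $M$ has rank at most $N$ and norm at most $|G|$. Hence
$$\sum_{k\le k_1}|e_k|\le\sum_{k\le k_1}\binom Nk|G|^k\le e^{C\eta\log(1/\eta)n^d}.$$
For small $\eta$, Lemma 15 shows that atypical $f$ contribute $o(1)$ to the expectation of this sum. The required weight is therefore $\sum_{k\le k_1}\mathbb E_fe_k+o(1)$.

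By orthogonality of characters, $\mathbb E_f\prod_{\sigma\in U}\xi_\sigma$ is the number of $\widehat G$-valued cycles with support $U$. By Lemma 16, the sum is $1+o(1)$. ∎

## 6. Proof of Theorem 1

We first show that, for every fixed $k$,
$$\mathbb E\,p^{kr_p}\le C\exp(Cn^{\gamma}).\tag{8}$$
Let $\epsilon=\epsilon_0/k$, and let $s$ count the classes in $H^{d-1}(T;\mathbb F_p)$ with $\|f\|\le\epsilon n^d$. Corollary 12 for $A=\mathbb F_p^k$ gives $\mathbb Es^k\le\exp(Cn^\gamma)$.

A uniform $k$-tuple of classes fails to be $\epsilon$-spread with probability at most $p^ks/p^{r_p}$. So $p^{kr_p}$ is at most $(2p^ks)^k$ plus twice the number of spread $k$-tuples. Proposition 13 now gives (8).

**(a)** Suppose every prime dividing $|G|$ has $\gamma(d,p)<0$. By Corollary 12, whp there is no nonzero class with $\|f\|\le\epsilon_0n^d$ modulo any of these primes. On this event the surjections $\Gamma\to G$ are exactly the $\epsilon_0$-spread classes.

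By (8) and Hölder's inequality, $|\mathrm{Hom}(\Gamma,G)|$ is bounded in $L^2$. So the complementary event is negligible, and Proposition 13 gives $\mathbb E|\mathrm{Sur}(\Gamma,G)|\to1$. Apply Wood's theorem.

For the other parts, let $Z_f$ count the cocycles of $T$ obtained from a fixed connected $f$ by relabelling vertices. If $f$ attains $\gamma$, Lemma 5(b) gives $\mathbb EZ_f\sim cn^\gamma$. Distinct copies represent distinct nonzero classes, since a nonzero cochain of bounded support has nonzero coboundary.

**(b)** The moment bounds are (8). Counting both spread classes and copies of $f$ gives $\liminf\mathbb E|\mathrm{Sur}(\Gamma,\mathbb F_p)|>1$. By uniform integrability, convergence to $\mathrm{CL}_p$ would force the limit 1.

**(c)** The upper bound follows from (8) and Markov's inequality.

Say that two copies *touch* if the union of their supports is connected. By (3), non-touching copies are negatively correlated. A touching pair is a connected vector-valued cochain of bounded size. So (5) and Lemma 5(b) show that $Z_f$ has mean and variance $O(n^\gamma)$, for every fixed connected $f$ with values in any $\mathbb F_p^k$.

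Apply Chebyshev's inequality to an $f$ attaining $\gamma$, and to the finitely many types of touching pairs of its copies. Whp, the cocycles of $T$ include at least $cn^\gamma$ copies, forming at most $Cn^\gamma$ touching pairs. By Turán's theorem, $c'n^\gamma$ of these copies are pairwise non-touching. Their coboundaries in the full simplex are nonzero and disjointly supported, so their classes are linearly independent. ∎

## 7. Proof of Theorem 2

**Constructions.** Coning $f$ at a new vertex preserves $|f|$, connectedness and rigidity. Hence $\gamma(d+1,p)\ge\gamma(d,p)+1$.

For $d=2$, the indicator of a pentagon over $\mathbb F_2$ has $\det L_f[S(f)]=4$, as in [M2]. Rigid cochains have $t\ge1$, so $\gamma(d,2)=d-2$.

Over $\mathbb F_3$, let $f=1$ on the oriented edges
$$ab,\ ax,\ yx,\ yz,\ bz,\ bc,\ bx',\ y'x',\ y'z',\ cz',\ ca.$$
Consecutive edges span allowed triangles, which force a real solution to be constant along this list. The allowed triangle $abc$ then forces it to vanish. So $f$ is rigid, $\gamma(2,3)\ge9-11$, and $d_3\le4$.

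Newman [N] constructs a 2-complex on $O(\sqrt{\log p})$ vertices with $p$-torsion in $H_1$. Its boundary matrix has rows that are independent over $\mathbb Q$ but dependent modulo $p$. A component of such a dependency is a rigid cochain with $O(\log p)$ edges. Coning gives $d_p=O(\log p)$.

**Large primes.** Let $p$ be odd. Let $f$ be connected and rigid over $\mathbb F_p$, with support $S$ and excess $t$. The allowed simplices containing exactly two cells of $S$ define a graph on $S$. Call its components *blocks*, and let $k$ be their number. Call an allowed simplex *big* if it contains at least three cells of $S$. It contains at most $t+2$ of them.

On the $i$th block, $f=a_iu_i$, where $a_i\in\mathbb F_p^\times$ and $u_i$ is an integer cochain with values $\pm1$ on that block. Since $p$ is odd, $u_i$ satisfies all the two-cell equations over $\mathbb Z$. By rigidity, the matrix $(\delta u_i(\sigma))$, with $\sigma$ big, has rational rank $k$. Modulo $p$ it annihilates $(a_i)$. So it has a nonzero $k\times k$ minor divisible by $p$. Thus $p\le(t+2)^k$, and every block meets a big simplex.

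Group the big simplices into clusters connected through shared cells of $S$. List $S$ so that, once a cell of a cluster is reached, the rest of the cluster follows, one big simplex at a time. A step listing $i\ge1$ new cells lists at least $\max(1,i-1)$ stale ones. So a cluster with $s\ge3$ cells has at least $(s-1)/2\ge s/3$ stale cells.

Hence $k\le3t$ and $p\le(t+2)^{3t}$. If $\gamma(d,p)\ge0$, we can take $t\le d-1$, which gives $p\le(d+1)^{3(d-1)}$.

**Dimension three.** Suppose $d=3$, $p$ is odd and $t\le2$. We derive a contradiction, which proves $d_p\ge4$. Let $m=|S|$ and let $b$ be the number of big simplices, so $1\le k\le b$. Two simplices share at most one cell, so each of the first three steps in a cluster lists a new cell. Therefore $b\le2$.

Suppose $S$ contains all four cells of a simplex. Listing these first accounts for both stale cells, so no other simplex is big. The minor above is then a sum of four signs, which cannot be a nonzero multiple of $p$.

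Otherwise, by Lemma 7, any connected closed subfamily of $S$ would have excess at least 3. So the connected 2-complex generated by $S$ has no 2-cycle, and its Euler characteristic is at most 1. Since $|V(S)|\ge m$, it has at least $2m-1$ ridges.

Form the bipartite *split graph*, which joins each cell $\rho\cup x\in S$ to the pair $(\rho,f(\rho,x))$, for each of its ridges $\rho$. Each block lies in one component. In an allowed simplex with exactly three cells of $S$, any two of them have different values at their common ridge. So at least $b+2$ ridges occur in two different pairs.

The split graph therefore has $3m$ edges and at least $m+(2m-1)+(b+2)$ vertices. It has at least $b+1$ components, contradicting $k\le b$. ∎

## 8. Proof of Theorem 3

Now $d=2$, so supports are graphs, and excess 1 means unicyclic.

**Lemma 17.** A connected rigid $A$-valued cochain of excess 1 takes a single nonzero value, which has order 2.

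*Proof.* A block that does not contain the whole cycle is a tree. Orienting it from one colour class to the other gives a nonzero real solution of the two-cell equations.

Suppose the cycle is an allowed triangle. Then its three edges lie in different components of the split graph, and so in different blocks. There are three independent solutions and only one further equation, contradicting rigidity.

So there are no further equations, and every block contains the cycle. Thus there is one block, and $f=\pm a$ on it. If $2a\ne0$, the signs give a real solution. ∎

**Local cocycles.** Call an $\mathbb F_2$-cochain *local* if it is connected, has excess 1, and has at most $\log n$ edges. Let $J$ count the local cocycles of $T$.

View a $j$-tuple of distinct local cochains as one $\mathbb F_2^j$-valued cochain. If it has positive weight and two of its members share a vertex, then by Lemma 17 some component has excess at least 2. By Proposition 10 and (3), such tuples have total weight $O(1/n)$.

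For disjoint tuples use Lemma 5(b), with Proposition 10 and (3) controlling the tails. The $j$th factorial moment of $J$ tends to $\lambda^j$, where
$$\lambda=\sum_S\frac{e^{-2|S|}\det L_{1_S}[S]}{|\mathrm{Aut}\,S|},$$
summed over isomorphism types of connected unicyclic graphs. So $J$ is asymptotically Poisson with mean $\lambda$.

To evaluate $\lambda$, expand the determinant as in Lemma 6; over $\mathbb F_2$ no allowed triangle has three support edges. Every cycle of a base is a knot, so it contains all $k$ edges of the cycle of $S$. Hence a base is a connected unicyclic subgraph of the line graph of $S$. Its squared minor is 4 for odd $k$ and 0 for even $k$.

At each cycle vertex of $S$, the cycle of the base passes from one cycle edge to the next through a sequence of $i\ge0$ other edges. When $k=3$ we need $i\ge1$. Each edge on this cycle carries a rooted tree, in which every node has a set of children at each of its two endpoints. With a factor $e^{-2}$ per edge, the exponential generating function of these trees is the least solution of $\theta=e^{-2}e^{2\theta}$.

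Each of the $k$ segments therefore contributes $x$, or $\theta x$ if $k=3$. Dividing by the $2k$ symmetries gives the stated value of $\lambda$.

**A conditional count.** Fix a 2-group $G$, a subgroup $G'\supset2G$, and $\mathbf a\in(G/G')^j$. For a tuple $\mathbf g=(g_1,\dots,g_j)$ of distinct local cochains, let $\tilde g$ be a $G$-valued lift of $\sum a_ig_i$ with the same support. Let $Z(\mathbf g,\mathbf a)$ count the $(\epsilon_0/2)$-spread $G'$-valued classes $f$ for which $\tilde g+f$ is a cocycle of $T$. We claim that
$$\mathbb E\sum_{\mathbf g}Z(\mathbf g,\mathbf a)\to\lambda^j,\tag{9}$$
where the sum is over tuples of distinct local cocycles of $T$.

If $f$ is spread but not $\eta$-typical, then extending the offending character to $G$ shows that $\tilde g+f$ is $(\eta/2)$-irregular. There are $e^{O(\log^2n)}$ possible tuples, so Lemma 14 makes these terms negligible.

For typical $f$, condition on $\mathbf g$ consisting of cocycles. This says that $T$ avoids a set $B$ of $O(n\log n)$ triangles. By Cauchy–Binet, the conditional law is determinantal for the rank $N$ projection $P'$ onto $(I-1_B)\operatorname{im}P$. Since $(I-P')P=(I-P')1_BP$,
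$$\|P-P'\|_{\rm HS}^2=2\|(I-P')P\|_{\rm HS}^2\le2\operatorname{tr}P[B]=O(\log n).$$

Off $B$, the coboundary $\delta\tilde g$ is $G'$-valued and is nonzero on only $O(\log^2n)$ triangles. Define $\xi$ from $f$ as in Proposition 13, for the group $G'$. Put $\xi'_\sigma=|G'|1_{\delta(\tilde g+f)(\sigma)=0}-1$ off $B$, and $\xi'=\xi$ on $B$. Then $\|P'\Xi'P'-P\Xi P\|_{\rm HS}=O(\log n)$. So the two traces in the proof of Proposition 13 change by $o(n^2)$, and the same truncation applies uniformly in $\mathbf g$.

For $U$ disjoint from $B$, the quantity $|\mathbb E_f\prod_U\xi'_\sigma|$ is at most the number of $\widehat{G'}$-valued cycles with support $U$. Let $\mathcal C$ count the nonzero such cycles of $T$ with at most $k_1$ triangles. The conditional expected number of typical $f$ is then
$$1+o(1)+O(\mathbb E[\mathcal C\mid T\cap B=\emptyset]).$$
After summing over $\mathbf g$, the last term contributes $O(\mathbb E[J^j\mathcal C])$. Lemma 16 for the group $\widehat{G'}\times\widehat{G'}$ gives $\mathbb E\mathcal C^2=o(1)$ when $\eta$ is small. Cauchy–Schwarz now proves (9).

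Apply (9) to tuples of length $j+i$, padding $\mathbf a$ with zeros. This gives $\mathbb E\big[\binom{J-j}i\sum_{\mathbf g}Z(\mathbf g,\mathbf a)\big]\to\lambda^{j+i}/i!$. By the Bonferroni inequalities,
$$\mathbb E\Big[1_{J=j}\sum_{\mathbf g}Z(\mathbf g,\mathbf a)\Big]\to e^{-\lambda}\lambda^j.\tag{10}$$

**The moments.** Identify $\mathbb F_2$ with $\frac12\mathbb Z/\mathbb Z$, and let $\mathcal L\subset\mathrm{Hom}(\Gamma,\mathbb Q/\mathbb Z)$ be spanned by the local cocycles. Let $\mathcal E$ be the event that the local cocycles are vertex-disjoint, and that every class in $H^1(T;|G|^{-1}\mathbb Z/\mathbb Z)$ with $\|\cdot\|\le\epsilon_0n^2$ lies in $\mathcal L$. By Propositions 10 and 11 and Lemma 17, $\mathcal E$ holds whp.

On $\mathcal E\cap\{J=j\}$, each ordering $\mathbf g$ of the local cocycles is a surjection $\Gamma\to\mathbb F_2^j$. Let $\Gamma'$ be its kernel. A surjection $\phi:\Gamma\to G$ determines $G'=\phi(\Gamma')$ and a surjection $\mathbf a:\mathbb F_2^j\to G/G'$. Moreover $\phi=\tilde g+f$ for a unique $G'$-valued class $f$.

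Conversely, any cocycle $\phi=\tilde g+f$ has $\phi(\Gamma')\subset G'$. We check that equality holds exactly when $f$ is spread. Let $\psi:G'\to\mathbb F_2$ be onto, and extend it to $\chi:G\to\mathbb Q/\mathbb Z$. Then $\psi$ kills $\phi(\Gamma')$ exactly when $\chi\tilde g+\psi f\in\mathcal L$. By $\mathcal E$, this holds if $\|\psi f\|\le\epsilon_0n^2/2$. By Lemma 8(a), it implies $\|\psi f\|=O(\log n)$.

So on $\mathcal E\cap\{J=j\}$,
$$j!\,|\mathrm{Sur}(\Gamma,G)|=\sum_{G'}\ \sum_{\mathbf a\text{ onto}}\ \sum_{\mathbf g}Z(\mathbf g,\mathbf a).$$
On $\{J=j\}$ both sides are $O(|\mathrm{Hom}(\Gamma,G)|)$, so by (8) the complement of $\mathcal E$ is negligible. From (10),
$$\mathbb E\big[|\mathrm{Sur}(\Gamma,G)|\ \big|\ J=j\big]\to M_G:=\sum_{G'\le G}|\mathrm{Sur}(\mathbb F_2^j,G/G')|.$$

Now $\mathrm{CL}_2(Y)\,|\mathrm{Sur}(Y,\mathbb F_2^j)|$ is a probability law. Its $G$-moment is the number of subgroups of $\mathbb F_2^j\times G$ projecting onto both factors. By Goursat's lemma this is $M_G$. Also $M_G\le C_j2^{j\operatorname{rank}G}=O(|\wedge^2G|)$. Wood's theorem identifies this law as the conditional limit of $\Gamma_2$. Averaging over the Poisson limit of $J$ proves the theorem. ∎

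## 9. Proof of Theorem 4

We first check that a nonzero rigid $\mathbb F_2$-cochain has at least five cells. Suppose it has at most four. An allowed simplex meeting the support contains two or four of its cells. One containing four would be the only such simplex, contradicting rigidity. So all of them are edges, and rigidity requires a cycle of length 3 or 4 with nonzero determinant.

Three pairwise adjacent cells either share a ridge or lie in one simplex. The latter is impossible if two of them form an edge. So the cycle either has a common ridge, and is singular as in Lemma 6, or is a chordless 4-cycle. Such a cycle consists of the cells $\nu ab,\nu cb,\nu ce,\nu ae$ for some $(d-2)$-set $\nu$. The real cochain equal to 1 on these four oriented cells shows that it too is singular.

By (2) and Lemma 8(a),
$$\pi(f)\le e^{-(d+1)|\delta f|/n}\le e^{-\|f\|}.$$
For $|f|=m\le n^{1/10}$, Lemma 5(a) gives $\pi(f)\le C(m/n)^m$, and $\pi(f)=0$ unless $f$ is rigid. Hence every nonzero class over $\mathbb F_2$ has $\pi(f)=O(n^{-5})$. It is a cocycle of the union with probability $\pi(f)^k$.

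Suppose $5k>d+3$, so that $k\ge2$. By (8), the expected number of cocycle classes of the union with $\|f\|>\epsilon_0n^d$ is at most $e^{-\epsilon_0n^d}\,\mathbb E2^{r_2}=o(1)$. By Corollary 12, the expected number of smaller connected minimal cocycles is $O(n^{d-2-5(k-1)})=o(1)$. So the homology vanishes whp.

Suppose $5k\le d+3$. Let $Z$ count the $(d-2)$-fold cones over pentagons that are cocycles of the union. By Lemma 5(b), $\mathbb EZ\sim cn^{d+3-5k}$. Non-touching copies are negatively correlated, and touching pairs contribute $O(n^{d-2}n^{-5(k-1)})$. Thus $\operatorname{Var}Z=O(\mathbb EZ)$, and $\mathbb P(Z>0)$ is bounded away from zero. ∎
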